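\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=1pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\sG}{\mathsf G}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Exact Free-Energy Asymptotics and Disorder Thresholds of\\
Brownian Directed Polymers with General Spatial Correlations}
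\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the quenched free energy $p(\beta)$ of a Brownian polymer in a
Gaussian environment, white in time and with spatial covariance $Q$, with the
top $\lambda(\beta)$ of the spectrum of $\Delta+\beta^2Q$. For every dimension,
covariance and temperature,
$\lambda(\beta/16)\le-p(\beta)\le\lambda(\beta)/2$. For $Q\ge0$ vanishing at
infinity, the thresholds for strong and very strong disorder differ if and only
if $Q$ is a Hardy weight with infinite Green potential. For $d\le2$ and $Q\ge0$
we prove $-p(\beta)\ge c\lambda(\beta)$ with an absolute constant $c$. For $d=2$
and $Q(x)=O(|x|^{-2})$ we prove $-p(\beta)\sim c_*\lambda(\beta)$ as
$\beta\downarrow0$, where $c_*$ does not depend on $Q$. For example,
$Q(x)=(1+|x|^2)^{-1}$ gives $-p(\beta)\sim4e^{-2\gamma}c_*e^{-\pi/\beta}$. For
correlated environments in this regime, only the leading order of
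$\log(-p(\beta))$ was known. The proofs use reverse hypercontractivity, Gaussian
convexity, a supersolution for the few-replica problem, and a Lindeberg
replacement.
\end{abstract}

\section{Introduction and main results}

\subsection{The model}

Let $B$ be a standard Brownian motion in $\R^d$ with transition density $p_t$.
Its law and expectation from $x$ are both written $P_x$, and $P=P_0$. Let $Q$ be
continuous and positive definite, with $Q(0)=1$. Let $\mathfrak H$ be the Hilbert
space spanned by vectors $e_x$ with $\ip{e_x}{e_y}=Q(x-y)$, and let $\omega$ be
an isonormal Gaussian process on $L^2(\R_+;\mathfrak H)$, with law $\Pp$. Put
$h_B(t)=\1_{[0,T]}(t)e_{B_t}$ and $H_T(B)=\omega(h_B)$. The normalized partition
function and the free energy are
\[
 W_T(\beta)=P\big[e^{\beta H_T(B)-\beta^2T/2}\big],\qquad
 p(\beta)=\lim_{T\to\infty}\frac1T\E\log W_T(\beta)\le0 .
\]
This is the model of \cite{RT,Lac11}. The martingale $W_T(\beta)$ has a limit
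which is either a.s.\ positive (weak disorder) or a.s.\ zero (strong disorder).
Disorder is very strong if $p(\beta)<0$. The corresponding thresholds are
\[
 \beta_c=\sup\{\beta:W_\infty(\beta)>0\}\ \le\
 \bar\beta_c=\sup\{\beta:p(\beta)=0\}.
\]

\subsection{The covariance and the second moment}

The second moment is a homogeneous pinning partition function:
\[
 S_T(\beta):=\E W_T(\beta)^2=P\Big[\exp\Big\{\beta^2\int_0^TQ(\sqrt2B_t)\dd t\Big\}\Big].
\]
By the Feynman--Kac variational formula \cite[Lemma~2.1]{CRW},
\begin{equation}\label{eq:lambda}
 \lambda(\beta):=\lim_{T\to\infty}\frac1T\log S_T(\beta)
 =\sup_{u\in H^1,\ \|u\|_2=1}\Big\{\beta^2\int Qu^2-\int|\nabla u|^2\Big\}.
\end{equation}
Two numbers attached to $Q$ will govern the thresholds:
\[
 \beta_H:=\sup\Big\{\beta:\beta^2\!\int Qu^2\le\int|\nabla u|^2\ \ \forall u\in H^1\Big\},
 \qquad \cG:=\int_0^\infty P[Q(\sqrt2B_t)]\dd t .
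\]
Thus $\beta_H>0$ means that $Q$ is a Hardy weight. For $Q\ge0$, we have
$\cG<\infty$ if and only if $d\ge3$ and $\int Q(x)|x|^{2-d}\dd x<\infty$.

Cao, Rang and Wu \cite{CRW} treat the product kernels
$Q\asymp\prod_j(1+|x_j|)^{-\alpha_j}$, with $\alpha_j\in(0,1)$ and
$\kappa=\sum_j\alpha_j$, and the radial kernels $Q\asymp(1+|x|)^{-\vartheta}$.
Both families serve as examples below.

\subsection{Main results}

The first theorem requires neither decay nor positivity of $Q$.

\begin{theorem}\label{thm:all}
For all $d$, $Q$, $\beta$ and $T$,
\begin{equation}\label{eq:all}
 \E\big[W_T(\beta)^{4/5}\big]\le S_T(\beta/16)^{-3/2},\qquad
 \frac{15}8\log S_T(\beta/16)\le-\E\log W_T(\beta)\le\frac12\log S_T(\beta).
\end{equation}
In particular, $\lambda(\beta/16)\le-p(\beta)\le\lambda(\beta)/2$.
\end{theorem}

\begin{theorem}\label{thm:thresholds}
\begin{enumerate}
\item For every $Q$, one has $\beta_H\le\bar\beta_c\le16\beta_H$.
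\item If $Q\ge0$, then $\beta_c>0$ if and only if $\cG<\infty$.
\item If $Q\ge0$, $\cG<\infty$ and $Q(x)\to0$ as $|x|\to\infty$, then
$\beta_c=\bar\beta_c$.
\end{enumerate}
Hence, for $Q\ge0$ vanishing at infinity, $\beta_c<\bar\beta_c$ if and only if
$\beta_H>0$ and $\cG=\infty$.
\end{theorem}

\begin{theorem}\label{thm:sub}
Let $0\le Q(x)\le C\prod_j(1+|x_j|)^{-\alpha_j}$, with $\alpha_j\in(0,1)$ and
$\kappa=\sum_j\alpha_j<2$. Suppose that $R^\kappa Q(Rx)\to Q_\infty(x)$ for a.e.\
$x$ as $R\to\infty$, where $Q_\infty$ is not a.e.\ zero. Then
$-p(\beta)\,\beta^{-4/(2-\kappa)}$ has a limit in $(0,\infty)$ as
$\beta\downarrow0$.
\end{theorem}

Taking $\alpha_j=\vartheta/d$, this includes the radial tails
$Q(x)\sim A|x|^{-\vartheta}$ with $\vartheta<\min(2,d)$. Below, $\gamma$ is
Euler's constant and $M(r)=\int_{|x|\le r}Q$.

\begin{theorem}\label{thm:2d}
There are absolute constants $0<c\le c_*\le1/2$ with the following properties.
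Let $Q\ge0$.
\begin{enumerate}
\item If $d\le2$, then $c\lambda(\beta)\le-p(\beta)\le\lambda(\beta)/2$ for every
$\beta$.
\item If $d=2$ and, as $|x|\to\infty$, either $|x|^2Q(x)=O(1)$ or
$|x|^2Q(x)=o(M(|x|))$, then
\[
 -p(\beta)\sim c_*\lambda(\beta)\qquad\text{as }\beta\downarrow0 .
\]
\item In particular, if $d=2$ and $Q(x)=O(|x|^{-\vartheta})$ with $\vartheta>2$, then
\begin{equation}\label{eq:int}
 -p(\beta)\sim4c_*\exp\Big\{-\frac{4\pi}{\beta^2\|Q\|_1}-2\gamma
 -\frac2{\|Q\|_1^2}\iint Q(x)Q(y)\log|x-y|\dd x\dd y\Big\}.
\end{equation}
If $d=2$ and $Q(x)=A|x|^{-2}+O(|x|^{-2-\eps})$ with $A,\eps>0$, then
\begin{equation}\label{eq:crit}
 -p(\beta)\sim4c_*\exp\Big\{-\frac{\pi}{\beta\sqrt A}-2\gamma+2m\Big\},\qquad
 m:=\lim_{r\to\infty}\Big(\frac{M(r)}{2\pi A}-\log r\Big).
\end{equation}
\end{enumerate}
\end{theorem}

We do not determine the value of $c_*$. We expect it to be minus the free energy
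of the critical stochastic heat flow \cite{CSZ,Tsai}, normalized to have
second-moment exponent one, but we neither prove nor use this. The factor $16$ is
not optimal.

\subsection{Separation and coincidence of the two thresholds}

For lattice polymers with independent disorder, $\beta_c=\bar\beta_c$ is a theorem
of Junk and Lacoin \cite{JL}. Hong, Xiong and Xu \cite{HXX} proved it for the
Brownian model with $Q(x)=(1+|x|^2)^{-\vartheta/2}$, $\vartheta>2$, $d\ge3$. In the
other direction, \cite{CRW} shows that $\beta_c=0<\bar\beta_c$ when $\kappa=2$, and
when $\vartheta=2$, $d\ge3$. Berger and Cottini \cite{BC} ask, for the lattice
model, which decay of the correlations makes $\bar\beta_c$ vanish.

Theorem~\ref{thm:thresholds}(i) answers this question in the Brownian setting, and
the remaining parts identify all cases of separation among nonnegative kernels
vanishing at infinity. For product kernels with $\kappa>2$, the inequality
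$\beta_c\le\bar\beta_c$ of \cite[Theorem~1.1(i)]{CRW} becomes an equality. If
$d\ge3$ and $Q\asymp|x|^{-2}(\log|x|)^{-a}$ at infinity, separation occurs exactly
for $0\le a\le1$. For $Q=(1+|x|^2)^{-1}$, Hardy's inequality gives
$(d-2)/2\le\bar\beta_c\le8(d-2)$. For all the critical kernels of \cite{CRW},
\eqref{eq:all} and Jensen's inequality give a rate in strong disorder:
$\E W_T^{4/5}\le(1+T)^{-c\beta^2}$.

Our proof of part (iii) follows the excursion strategy of \cite{JL,HXX} and the
It\^o computation of Carmona and Hu \cite{CH}. Since $\bar\beta_c>\beta_H$ for the
kernels of \cite{HXX}, the factor $16$ cannot be replaced by $1$, and
Theorem~\ref{thm:2d}(i) is false for $d\ge3$.

\subsection{Earlier free-energy estimates}

The order $\beta^{4/(2-\kappa)}$ in Theorem~\ref{thm:sub} is due to Lacoin
\cite{Lac11} for radial kernels and to \cite{CRW} for product kernels. In
dimension two, \cite[Theorem~1.2]{CRW} gives $\log(-p)\asymp-\beta^{-2}$ for
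$\vartheta>2$ and $\log(-p)\asymp-\beta^{-1}$ for $\vartheta=2$. On the lattice,
Berger and Cottini \cite{BC} found the leading constant of $\log(-p)$ for summable
covariances and for tails $(\log|x|)^a|x|^{-2}$, $a>-1$. Such tails are covered by
Theorem~\ref{thm:2d}(ii).

For independent disorder on $\mathbb Z^2$, the estimate of Berger and Lacoin
\cite{BL} was sharpened to $-p\asymp\lambda$ by Berger, Caravenna and Turchi
\cite{BCT} and Berger and Nakajima \cite{BN}. Conjecture~1 of \cite{BN} states that
the ratio converges. Theorem~\ref{thm:2d}(ii) proves the Brownian analogue of this
conjecture and shows that the limit is the same for integrable and for critical
correlations.

The last inequality in \eqref{eq:all} is a direct consequence of Chen's convexity
theorem \cite{Chen}, which Liu and Xie \cite{LX} applied to Gaussian polymers; we
do not claim it as new. We take from \cite{BCT} the use of local partition
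functions as a test statistic, from \cite{BN} the idea of controlling an energy of
the endpoint measure, and from \cite{Tsai} the replacement of one time block at a
time.

\subsection{Organization}

Section~\ref{sec:gauss} proves Theorems~\ref{thm:all} and~\ref{thm:sub}, and
Section~\ref{sec:thr} proves Theorem~\ref{thm:thresholds}.
Section~\ref{sec:few} contains moment estimates in dimension two that are uniform
in the kernel. The three parts of Theorem~\ref{thm:2d} are proved in
Section~\ref{sec:order}, Section~\ref{sec:exact} and Appendix~\ref{app}.

\section{Second moments, Gaussian convexity, and reverse hypercontractivity}
\label{sec:gauss}

\subsection{Notation and quoted inequalities}

A \emph{kernel} is a continuous positive definite function $V$, such as
$\beta^2Q$. Except in Section~\ref{sec:proofall}, we absorb $\beta$ in the
environment and write $p(V)$, $S_T(V)$, $\lambda(V)$. The last two make sense for
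any bounded potential. Replacing $V$ by $R^2V(R\,\cdot)$ multiplies both $p$ and
$\lambda$ by $R^2$.

Let $Z_{s,t}(x,y)$ be the normalized point-to-point partition function on $[s,t]$.
We write $Z_{s,t}(\rho,h)$ for its integral against $\rho(\mathrm dx)h(y)\dd y$, and
$W_t(\rho)=Z_{0,t}(\rho,1)$. The symbol $\square$ denotes a unit cube of the
integer grid, and $f=\1_{[0,1)^d}$. With
\[
 \cH=\Delta+V,\qquad \cH_n=\frac12\sum_{i\le n}\Delta_i+\sum_{i<j\le n}V(x_i-x_j),
\]
we have $\E\prod_{i\le n}Z_{0,t}(x_i,y_i)=e^{t\cH_n}(x,y)$. The operator $\cH_2$ is
the sum of $\cH$, in the variable $x_1-x_2$, and a Laplacian in the center of mass.
We use the following known results.

\smallskip\noindent\emph{Kahane's inequality} \cite{Kah}. If the covariance of the
Gaussian path weights is decreased pointwise, then $\E F(W)$ increases for concave
$F$, where $W$ is the normalized partition function.

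\smallskip\noindent\emph{Borell's inequality} \cite{Bor}. On a Gaussian space, let
$\sM_rF(\omega)=\E'F(r\omega+\sqrt{1-r^2}\,\omega')$ and
$\|F\|_q=(\E F^q)^{1/q}$. If $F>0$, $q<q'<1$ and $r^2(1-q)\le1-q'$, then
$\|\sM_rF\|_q\ge\|F\|_{q'}$.

\smallskip\noindent\emph{Chen's theorem} \cite[Theorem~1]{Chen}. If $F$ is a convex
function of a Gaussian vector, with all positive exponential moments finite, then
$\Phi(q)=q^{-1}\log\E e^{qF}$, $\Phi(0)=\E F$, is convex on $\R$. Let
$W=W_t(\rho)$ with $\rho$ a probability measure. Conditional expectations of $W$
given finitely many coordinates of $\omega$ are log-convex in these coordinates.
They converge to $W$ together with all positive and negative moments. So the
theorem applies to $F=\log W$, and $\Phi(1)=0$. Comparing slopes with the slope on
$[1,2]$ gives, for $0<s<1$,
\begin{equation}\label{eq:chen}
 -\E\log W\le\tfrac12\log\E W^2,\qquad \E W^{-2}\le(\E W^2)^3,\qquad
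 \tfrac1s\log\E W^s\le\E\log W+\tfrac s2\log\E W^2 .
\end{equation}

\noindent\emph{Khas'minskii's lemma.} If $U\ge0$ and
$\sup_x\int_0^t(p_{2r}*U)(x)\dd r\le\frac12$, then $S_t(U)\le2$ and
$\lambda(U)\le(\log2)/t$. The value $t=\infty$ is allowed.

\smallskip\noindent\emph{Davies' bound} \cite[Chapter~3]{Dav}. If $U$ is bounded
and $D\Delta+U\le c$ on $L^2$, then for every vector $v$,
\begin{equation}\label{eq:davies}
 \big\|e^{v\cdot x}e^{t(D\Delta+U)}e^{-v\cdot x}\big\|_{2\to2}\le e^{(c+D|v|^2)t}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:all}}\label{sec:proofall}

The last inequality in \eqref{eq:all} is contained in \eqref{eq:chen}, and the
second follows from the first by Jensen's inequality. To prove the first, put
\[
 b=\beta/16,\qquad S=S_T(b),\qquad X=W_T(b/2),\qquad
 L=b^2\int_0^TQ(B_t-B'_t)\dd t,
\]
where $B'$ is an independent Brownian motion with law $P'$. Since $\E X=1$,
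H\"older's inequality and the Cameron--Martin formula give
\begin{equation}\label{eq:holder}
 \big(\E W_T(\beta)^{4/5}\big)^{5/4}\le\E\big[W_T(\beta)X^{-1/4}\big]
 =P\big[\E X(\omega+\beta h_B)^{-1/4}\big].
\end{equation}

We first apply Borell's inequality in the environment. Fix $B$ and set
$U=P'[e^{8L}e^{bH_T(B')-b^2T/2}]$. The shift by $\beta h_B$ adds $8L$ to
$\frac b2H_T(B')$, so $X(\omega+\beta h_B)=\sM_{1/2}U$. Since
$\frac14\cdot\frac54\le\frac13$, we have $\|\sM_{1/2}U\|_{-1/4}\ge\|U\|_{2/3}$. By
Cauchy--Schwarz in $B'$ and H\"older in $\omega$,
\[
 P'[e^{4L}]=\E P'\big[e^{4L}e^{bH_T(B')-b^2T/2}\big]
 \le\E\big[U^{1/2}W_T(b)^{1/2}\big]\le\|U\|_{2/3}^{1/2}S^{1/4}.
\]
Therefore
\[
 \E X(\omega+\beta h_B)^{-1/4}\le\|U\|_{2/3}^{-1/4}\le S^{1/8}\,P'[e^{4L}]^{-1/2}.
\]

Next we apply Borell's inequality on Wiener space. Let
$F(w)=\exp\{4b^2\int_0^TQ(\sqrt2w_t)\dd t\}$. Then
$P'[e^{4L}]=\sM_{1/\sqrt2}F(B)$ and $\|F\|_{1/4}=S^4$. Since
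$\frac12\cdot\frac32=\frac34$, we obtain $\|\sM_{1/\sqrt2}F\|_{-1/2}\ge S^4$, that
is, $P[P'[e^{4L}]^{-1/2}]\le S^{-2}$. So \eqref{eq:holder} is at most $S^{-15/8}$.
\qed

\subsection{Proof of Theorem~\ref{thm:sub}}

\begin{lemma}\label{lem:lip}
For nonnegative kernels $V,V'$ and $a>0$,
$|p(V)-p(V')|\le\frac2a\lambda(V+V'+a|V-V'|)$.
\end{lemma}

\begin{proof}
Let $W$ and $\mu_r$ be the partition function and the polymer measure for the
kernel $V_r=(1-r)V+rV'$. For a potential $U$, write $L(U)=\int_0^TU(B_t-B'_t)\dd t$.
Gaussian integration by parts gives
$\partial_r\E\log W=-\frac12\E\mu_r^{\otimes2}[L(V'-V)]$. Since $V_r\ge0$, the shift
by $h_B+h_{B'}$ increases $W$. Hence, for $F\ge0$, \eqref{eq:chen} gives
\[
 \E\mu_r^{\otimes2}[F]=P^{\otimes2}\big[Fe^{L(V_r)}\,\E W(\omega+h_B+h_{B'})^{-2}\big]
 \le S_T(V_r)^3\,P^{\otimes2}\big[Fe^{L(V_r)}\big].
\]
Take $F=e^{aL(|V-V'|)}$. By Jensen's inequality,
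$a\,\E\mu_r^{\otimes2}[L(|V-V'|)]\le4\log S_T(V+V'+a|V-V'|)$. Integrate in $r$,
divide by $T$, and let $T\to\infty$.
\end{proof}

Let $R=\beta^{-2/(2-\kappa)}$ and $V_R=R^\kappa Q(R\,\cdot)$, so that
$p(V_R)=\beta^{-4/(2-\kappa)}p(\beta)$. We have $V_R\le CJ$ with
$J(x)=\prod_j|x_j|^{-\alpha_j}$, and $p_{2t}*J\le Ct^{-\kappa/2}$. The integral
$\int_\square J$ tends to zero as $\square$ goes to infinity. Dominated convergence
therefore gives $\sup_\square\int_\square|V_R-Q_\infty|\to0$, and then
\[
 \sup_x\int_0^1(p_{2t}*|V_R-V_{R'}|)(x)\dd t\longrightarrow0\qquad(R,R'\to\infty).
\]
By Khas'minskii's lemma,
$\limsup_{R,R'}\lambda(V_R+V_{R'}+a|V_R-V_{R'}|)\le C$, with $C$ independent of $a$.
Lemma~\ref{lem:lip} shows that $p(V_R)$ is Cauchy.

To see that the limit is negative, choose $u\in C_c^\infty$ with $\|u\|_2=1$ and
$\int Q_\infty u^2>0$. Theorem~\ref{thm:all} and the test function
$\ell^{-d/2}u(\cdot/\ell)$ give
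\[
 -\lim p(V_R)\ge\frac{\ell^{-\kappa}}{256}\int Q_\infty u^2-\ell^{-2}\int|\nabla u|^2,
\]
which is positive for large $\ell$. \qed

\section{Fractional moments and the two thresholds}\label{sec:thr}

\subsection{Coarse graining}

For $s\in(0,1)$ and $T\ge1$, let $M_s(T)=\sup_\rho\E W_T(\rho)^s$, the supremum
being over probability measures on $[0,\sqrt T)^d$. The next lemma is the usual
coarse graining; compare \cite[Section~3]{CRW}.

\begin{lemma}\label{lem:cg}
With $M=M_s(T)$ and $C=C(s,d)$, we have
$p\le(sT)^{-1}\log\big(CM(1+\log\frac1M)^{d/2}\big)$.
\end{lemma}

\begin{proof}
Let $I_z=\sqrt T(z+[0,1)^d)$. Decompose $W_{nT}$ according to the boxes visited at
times $T,\dots,nT$. Subadditivity of $x^s$, independence in time and translation
invariance give
\[
 \E W_{nT}^s\le\Big(\sum_{z\in\mathbb Z^d}\sup_\rho\E Z_{0,T}(\rho,\1_{I_z})^s\Big)^n .
\]
Each summand is at most $M$, and by Jensen's inequality at most $Ce^{-s|z|^2/4}$.
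Use the first bound for $|z|^2\le C(1+\log\frac1M)$ and the second otherwise.
Finally, $s\,\E\log W_{nT}\le\log\E W_{nT}^s$.
\end{proof}

Let $\widehat\Pp$ be the joint law of path and environment whose density with
respect to $P_\rho\otimes\Pp$ is the normalized exponential weight. Its environment
marginal is $W_T(\rho)\Pp$. For every event $\cA$ of the environment,
Cauchy--Schwarz gives
\begin{equation}\label{eq:test}
 \E W_T(\rho)^{1/2}\le\Pp(\cA)^{1/2}+\widehat\Pp(\cA^c)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:start}
We have $t^{-1}\E\log W_t(f)\to p$. Under strong disorder, $W_t(f)\to0$ a.s.
\end{lemma}

\begin{proof}
By concavity, $\E\log W_t(f)\ge\E\log W_t$. Conversely, apply Jensen's inequality to
the path law proportional to $Z_{1,t+1}(B_1,1)P(\mathrm dB)$. As $p_1\ge cf$, this
gives $W_{t+1}\ge c\,e^{N-V(0)/2}Z_{1,t+1}(f,1)$. Here $N$ is an average of $H_1(B)$,
and given the noise after time $1$ it is centered Gaussian with variance at most
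$V(0)$. Both assertions follow, the second because the martingale $W_t(f)$ then
tends to zero in probability.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:thresholds}}

Part (i) follows from Theorem~\ref{thm:all}, since $\lambda(\beta)=0$ exactly when
$\beta\le\beta_H$. If $\cG=\infty$, Jensen's inequality gives
$S_T(\beta/16)\to\infty$ for every $\beta>0$, so $W_\infty(\beta)=0$ by
\eqref{eq:all}. Suppose $\cG<\infty$. The positive definite function $p_{2t}*Q$ is
maximal at the origin. By Khas'minskii's lemma, $W_T(\beta)$ is bounded in $L^2$ for
small $\beta$. This proves (ii).

Assume the hypotheses of (iii), and let $\sG=(-\Delta)^{-1}$. Fix $\beta>\beta_c$
and put $V=\beta^2Q$. We must show that $p(V)<0$. The integral
$\int_t^\infty p_{2r}*V\dd r$ is uniformly small for large $t$. Hence
$\sG V\in C_0(\R^d)$, and $\|\sG(V\1_{|x|>R})\|_\infty\to0$ as $R\to\infty$.

\paragraph{Step 1: $\lambda(V)>0$.}
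Suppose not, and take $r>1$ with $\beta/r>\beta_c$. Put $V_1=r^{-2}V\1_{|x|\le R}$.
Then $\|V_1^{1/2}\sG V_1^{1/2}\|_{2\to2}\le r^{-2}$. By Young's inequality, a fixed
power of $\sG V_1$ maps $L^2(\{|x|\le R\})$ into $L^\infty$. So
$S_\infty(rV_1)=\sum_nr^n((\sG V_1)^n1)(0)<\infty$. For large $R$, H\"older's
inequality and Khas'minskii's lemma, applied to $r^{-2}V-V_1$, give
$S_\infty(r^{-2}V)<\infty$. This is weak disorder at $\beta/r$, a contradiction.

\paragraph{Step 2: localized excursions.}
Since $V$ vanishes at infinity, $\lambda=\lambda(V)$ is an eigenvalue of $\cH$,
with a positive even eigenfunction $\phi\in C_0$. Put $\psi=K\phi-\sG V\in C_0$.
Then
\[
 \cH\psi=K\lambda\phi+V-V\,\sG V\ge V/2
\]
for large $K$, because $\sG V\le1/2$ outside a compact set. Write $W_t=W_t(f)$, let
$\rho_t=Z_{0,t}(f,\cdot)/W_t$, and set
\[
 I_t=\ip{\rho_t}{V*\rho_t},\qquad J_t=\ip{\rho_t}{\psi*\rho_t},\qquad
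 \eps_t=\|\psi*\rho_t\|_\infty\ge|J_t| .
\]
By It\^o's formula, $\log W_t=N_t-\frac12\langle N\rangle_t$, where $N$ is a
continuous martingale with $\langle N\rangle_t=\int_0^tI_r\dd r$. Since $W_t\to0$ by
Lemma~\ref{lem:start}, $\int_0^\infty I_t\dd t=\infty$. Also by It\^o's formula, the
drift of $J_t$ is
\[
 \ip{\rho_t}{(\cH\psi)*\rho_t}-4\ip{\rho_t\,(\psi*\rho_t)}{V*\rho_t}+3J_tI_t
 \ \ge\ (\tfrac12-7\eps_t)I_t .
\]
Let $\tau$ be the hitting time of a level $v\ge1$ by $W$. As $W$ is a continuous
martingale going from $1$ to $0$, $\Pp(\tau<\infty)=1/v$. Let $\sigma$ be the first
time after $\tau$ at which $\eps_t\ge1/28$. On $\{\tau<\infty\}$, optional stopping
gives $\E[\int_\tau^\sigma I_t\dd t\mid\cF_\tau]\le2/7$, where $(\cF_t)$ is the
filtration of the noise. Thus $\sigma<\infty$ and
$\E[|\log(W_\sigma/W_\tau)|\mid\cF_\tau]\le\sqrt{2/7}+1/7<1$. So $W_\sigma\ge e^{-2}v$
with conditional probability at least $1/2$. Since $\psi\in C_0$, some unit cube has
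$\rho_\sigma$-mass bounded below by a constant.

We conclude that there is $c_1\in(0,1)$ with the following property. For each
$u\ge1$ there are a stopping time $\sigma\le t_0(u)$, an $\cF_\sigma$-measurable cube
$\square'$, and an event in $\cF_\sigma$, called \emph{success}, on which
$Z_{0,\sigma}(f,\1_{\square'})\ge u$, and whose probability $\pi$ is at least $c_1/u$.
By optional stopping, $\pi\le1/u$.

\paragraph{Step 3: a test.}
Start this experiment at time $t$ from the uniform law on a cube $\square$. After a
success, wait one unit of time and restart from the uniform law on $\square'$. Let
$E_k(t,\square)$ be the event of $k$ consecutive successes. It depends on the noise
in $[t,t+k(t_0+1)]$, and $\Pp(E_k)=\pi^k\le u^{-k}$. Put
\[
 a_k=\E\big[W_{k(t_0+1)}(f)\,\1_{E_k(0,[0,1)^d)}\big],\qquad
 c_2=\inf_{x,y\in\square}p_1(x-y).
\]
The event $E_k$ does not involve the noise in $(\sigma,\sigma+1]$. Averaging over
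this noise leaves, after a success, a density at least $c_2u$ on $\square'$. The
strong Markov property of the noise gives $a_k\ge\pi c_2u\,a_{k-1}$. Hence
$a_k\ge c_3^k$ with $c_3=c_1c_2$.

Fix $u=c_3^{-2(d+3)}$. For large $T$, let $k$ be the largest integer with
$c_3^k\ge T^{-1/2}$, and let $\ell=k(t_0+1)+1$. Let $\cA$ be the union of the events
$E_k(i\ell+1,\square)$ over $0\le i<\lfloor T/\ell\rfloor$ and over the cubes meeting
$[-T,T]^d$. Then $\Pp(\cA)\le CT^{d+1}u^{-k}\to0$.

Under $\widehat\Pp$, condition on the path and the noise up to time $i\ell$, and let
$\square$ contain $B_{i\ell}$. The density of $B_{i\ell+1}$ is at least $c_2$ on
$\square$, so $E_k(i\ell+1,\square)$ has conditional probability at least $c_2a_k$.
Therefore
\[
 \widehat\Pp(\cA^c)\le(1-c_2T^{-1/2})^{\lfloor T/\ell\rfloor}
 +P_\rho\Big(\sup_{t\le T}|B_t|>T\Big)\longrightarrow0,
\]
uniformly over $\rho$ supported in $[0,\sqrt T)^d$. By \eqref{eq:test},
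$M_{1/2}(T)\to0$, and Lemma~\ref{lem:cg} gives $p(V)<0$. \qed

\section{Few-replica estimates in dimension two}\label{sec:few}

From now on, $d=2$ and $V\ge0$ is a kernel with $\lambda(V)=1$. Constants do not
depend on $V$; in particular they do not depend on $V(0)$. Let
$g(x)=K_0(\sqrt2|x|)/2\pi$ be the Green function of $2-\Delta$, and put
\[
 \varphi=\int_0^\infty e^{-2t}e^{t\cH}1\dd t\ge\frac12,\qquad \mu=V\varphi+1 .
\]

\subsection{Two replicas}

\begin{lemma}\label{lem:two}
The function $\varphi$ is bounded, $\varphi=g*\mu$, and:
\begin{enumerate}
\item $\int_\square\mu\le C$ and $\|\varphi\|_{L^q(\square)}\le C_q$, for all
$\square$ and $q<\infty$;
\item $e^{\cH}(x,y)\le C\varphi(x)\varphi(y)$;
\item $ce^t\le\E W_t(f)^2\le Ce^{2t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:davies} with $|v|=1/2$, we have
$\|\1_\square e^{t\cH}\1_{\square'}\|_2\le Ce^{5t/4-\operatorname{dist}(\square,\square')/2}$.
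Summing over $\square'$ gives $\|\varphi\|_{L^2(\square)}\le C$. Since
$e^{\cH}u\le e^{V(0)}p_2*u$ for $u\ge0$, the function $\varphi$ is bounded, though
not uniformly in $V$. It solves $(2-\Delta)\varphi=\mu$. Testing this equation
against a bump function bounds $\int_\square\mu$. As
$\sum_\square\|g\|_{L^q(\square)}<\infty$, Minkowski's inequality completes (i).

For $u=\varphi v\in H^1$, integration by parts gives
\[
 \mathcal Q(v):=\ip u{(2-\cH)u}=\int\varphi^2|\nabla v|^2+\int\varphi v^2
 \ge\tfrac14\|v\|_{H^1}^2 .
\]
Thus $\sum_\square\|v\|_{L^8(\square)}^2\le C\mathcal Q(v)$ by Sobolev's inequality.
By (i) and H\"older's inequality,
\begin{equation}\label{eq:sob}
 \Big(\int v^4\varphi^2\Big)^{1/2}\le C\mathcal Q(v),\qquad
 \sum_\square\|u\|_{L^4(\square)}^2\le C\mathcal Q(v).
\end{equation}
The semigroup $\varphi^{-1}e^{t(\cH-2)}\varphi$ is symmetric and sub-Markov on
$L^2(\varphi^2\dd x)$, with form $\mathcal Q$. By \cite[Theorem~2.4.2]{Dav}, the
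first inequality in \eqref{eq:sob} bounds its density with respect to
$\varphi^2\dd x$ by $Ct^{-2}$. This is (ii).

The upper bound in (iii) follows from $e^{t\cH}1\le2e^{2t}\varphi$. For the lower
bound, let $t\ge1$ and choose $u\ge0$ with $\|u\|_2=1$ and $\ip u{\cH u}\ge1-1/t$.
Then $\|e^{t\cH/2}u\|_2\ge e^{(t-1)/2}$ by the spectral theorem and Jensen's
inequality. Put $c_\square=\|u\|_{L^4(\square)}$ and $w=\sum c_\square\1_\square$, so
that $\sum c_\square^2\le C$ by \eqref{eq:sob}. We have
$\|u\1_{u>Kw}\|_2^2\le K^{-2}\sum c_\square^2$, which is at most $1/16$ for a large
absolute $K$. Hence $K\|e^{t\cH/2}w\|_2\ge(e^{-1/2}-\frac14)e^{t/2}$. By Schur's test,
\[
 ce^t\le\ip w{e^{t\cH}w}\le C\sup_\square\int_\square e^{t\cH}1 .
\]
Finally, $e^{t\cH}1(x-y)=\E W_t(x)W_t(y)$, and a sum of two unit squares is covered
by four. So the last integral is at most $4\E W_t(f)^2$, by Cauchy--Schwarz and
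stationarity.
\end{proof}

\subsection{A supersolution for several replicas}

For point interactions, the finiteness of the $n$-body binding energy is known
\cite{DFT,GQT}. We need a bound that is uniform over all nonnegative potentials.
The idea is to regard $\varphi=g*\mu$ as a mixture of shifted point interactions.

\begin{proposition}\label{prop:few}
For $n\in\{2,3,4\}$ there is a bounded function $\Psi\ge1$ on $\R^{2n}$ with
\[
 e^{t\cH_n}\Psi\le e^{Ct}\Psi,\qquad\sup_\square\|\Psi\|_{L^{16}(\square)}\le C .
\]
Consequently, $\|e^{t\cH_n}\|_{2\to2}\le e^{Ct}$ and $\E W_t(f)^n\le Ce^{Ct}$.
\end{proposition}

\begin{proof}
Let $e,e'$ range over the $N=\binom n2$ pairs $i<j$, ordered in some way. The process
$(B^i-B^j)_{i<j}$ in $(\R^2)^N$ has generator
\[
 \cD=\sum_e\Delta_e+\frac12\sum_{e\ne e'}\sigma_{ee'}\nabla_e\cdot\nabla_{e'},
 \qquad\sigma_{ee'}\in\{0,\pm1\}.
\]
Let $\Gamma$ be the associated nonnegative bilinear form in the gradients, so that
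$\cD e^F=e^F(\cD F+\Gamma(F,F))$. For $\xi\in(\R^2)^N$, put $r_e=|\xi_e|$ and
\[
 U=-b\sum_er_e-a\sum_{e<e'}\log(r_e+r_{e'}),\qquad
 \Theta=e^U\prod_eg(\xi_e),
\]
where $a,b>0$ will be chosen below. Write
\[
 X=\sum_{e<e'}\frac1{r_er_{e'}},\qquad Y=\sum_e\frac1{r_e},\qquad
 A=\sum_{e<e'}\frac1{r_e+r_{e'}} .
\]
Then $A^2\le CX$, $AY\le CX$ and $A\le CY$.

We first compute where all $r_e>0$. There $\cD r_e=1/r_e$, $\Gamma(r_e,r_e)=1$ and
$|\Gamma(r_e,r_{e'})|\le1/2$ for $e\ne e'$. Hence
\[
 \cD\log(r_e+r_{e'})\ge\frac1{r_er_{e'}}-\frac3{(r_e+r_{e'})^2}\ge\frac1{4r_er_{e'}},
 \qquad\text{so}\qquad\cD U\le-bY-\frac a4X .
\]
Also $|\nabla U|\le C(b+aA)$. Put $l_e=\log g(\xi_e)$. Because the singularity of $g$
is only logarithmic, $|\nabla l_e|\le\eps/r_e+C_\eps$ for every $\eps>0$. Using
$\Delta g=2g$, we obtain for $\eps\le a\le1$
\begin{align*}
 \frac{\cD\Theta}\Theta
 &=2N+\sum_{e\ne e'}\Gamma(l_e,l_{e'})+2\sum_e\Gamma(l_e,U)+\Gamma(U,U)+\cD U\\
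 &\le\Big(-\frac a4+Ca^2\Big)X+\big(-b+C\eps b+CC_\eps\big)Y+C(1+b+C_\eps)^2 .
\end{align*}
Choose $a$ small, then $\eps$ small, then $b$ large. This gives $\cD\Theta\le C\Theta$.

For small $a$, the function $\Theta(1+X+Y)$ is integrable. Each set
$\{r_e=r_{e'}=0\}$ has codimension four, and cutting it off at distance $\delta$
costs $O(\delta^{2-Ca}|\log\delta|^N)$. On $\{r_e=0\}$, Green's formula produces only
the flux of $\nabla g$. Thus, as distributions,
\[
 \cD\Theta\le C\Theta-\sum_e\delta_0(\xi_e)\,e^U\big|_{r_e=0}\prod_{e'\ne e}g(\xi_{e'}).
\]
Convolve with $\mu^{\otimes N}$, and let $\Psi=\Theta*\mu^{\otimes N}$, a bounded
continuous function. In the $e$-th term, the convolution turns $\delta_0(\xi_e)$ into
\[
 \mu(\xi_e)\ge V(\xi_e)\varphi(\xi_e)=V(\xi_e)\int g(\xi_e-y)\mu(y)\dd y .
\]
Since $U$ is decreasing in $r_e$, we have $e^U|_{r_e=0}\ge e^U$. So the $e$-th term
is at least $V(\xi_e)\Psi$, and
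\[
 \cD\Psi+\sum_eV(\xi_e)\Psi\le C\Psi .
\]
Mollification and It\^o's formula give $e^{t\cH_n}\Psi\le e^{Ct}\Psi$, where $\Psi$ is
now evaluated at $\xi_{ij}=x_i-x_j$.

As $\mu\ge1$, we have $\Psi\ge\int\Theta$, and we normalize by this constant. As
$r_e+r_{e'}\ge\sqrt{r_er_{e'}}$, we have $\Psi\le C\prod_e(k*\mu)(\xi_e)$ with
$k(x)=g(x)|x|^{-a(N-1)/2}$. For small $a$,
$\sum_\square\|k\|_{L^{16N}(\square)}<\infty$. Lemma~\ref{lem:two}(i) and the
inequalities of Minkowski and H\"older give the $L^{16}$ bound. The operator bound is
Schur's test with $\Psi$, and $\E W_t(f)^n\le\ip{f^{\otimes n}}{e^{t\cH_n}\Psi}$.
\end{proof}

\section{The order of the free energy in dimensions one and two}\label{sec:order}

We prove Theorem~\ref{thm:2d}(i). The upper bound is in Theorem~\ref{thm:all}. A
kernel on $\R$ can be regarded as a kernel on $\R^2$ that ignores the second
coordinate, which changes neither $p$ nor $\lambda$. By scaling, it suffices to show
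that $p(V)\le-c$ when $d=2$ and $\lambda(V)=1$.

\subsection{A decoupled environment}

Let $\tau\ge1$, $T=2n\tau$ and $J_k=((2k-1)\tau,2k\tau]$ for $1\le k\le n$. Take
independent copies $\omega^{k,\square}$ of the environment. Let $\square_k$ be the
square containing $B_{(2k-1)\tau}$. In the decoupled model, the path feels
$\omega^{k,\square_k}$ during $J_k$, and no noise at other times. Since $V\ge0$, this
decreases all covariances. By Kahane's inequality, it suffices to bound $M_{1/2}(T)$
in the decoupled model.

Let $1+\zeta_{k,\square}$ be the partition function on $J_k$ in the noise
$\omega^{k,\square}$, started from the uniform law on $\square$. The variables
$\zeta_{k,\square}$ are i.i.d.\ and centered. By Section~\ref{sec:few}, their variance
satisfies $\sigma^2\ge ce^\tau-1$, and $\E[(1+\zeta)\zeta^2]\le C_\tau$. Let $\Lambda$ be
the set of squares meeting $[-R\sqrt T,R\sqrt T]^2$, where $R\ge1$, and put
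\[
 X=\sum_{k\le n}\sum_{\square\in\Lambda}\zeta_{k,\square},\qquad
 \E X^2=n|\Lambda|\sigma^2\le CR^2n^2\tau\sigma^2 .
\]

\subsection{The change of measure}

Under $\widehat\Pp$, condition on the path up to time $(2k-2)\tau$, where it is at $x$,
and on the noises of the earlier blocks. The conditional mean of
$\zeta_{k,\square_k}$ is
\[
 \sum_\square\int_\square p_\tau(y-x)\operatorname{Cov}\big(W_\tau(y),W_\tau(\1_\square)\big)\dd y
 \ \ge\ \sigma^2\sum_\square\inf_{y\in\square}p_\tau(y-x)\ \ge\ c_0\sigma^2,
\]
because the covariance is nonnegative and has integral $\sigma^2$ over $\square$. Here
$c_0$ is absolute. In the same way, the conditional second moment is at most
$\sum_\square\sup_\square p_\tau(\cdot-x)\,\E[(1+\zeta)\zeta^2]\le C_\tau$. Thus
$\sum_k\zeta_{k,\square_k}$ is at least $c_0n\sigma^2$ plus a centered martingale of
variance at most $nC_\tau$.

Given the path, the variables $\zeta_{k,\square}$ with $\square\ne\square_k$ keep their
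original joint law. For $\cA=\{X\ge c_0n\sigma^2/2\}$, Chebyshev's inequality therefore
gives
\[
 \Pp(\cA)\le\frac{CR^2\tau}{\sigma^2},\qquad
 \widehat\Pp(\cA^c)\le P_\rho\Big(\sup_{t\le T}|B_t|>R\sqrt T\Big)
 +\frac{CR^2\tau}{\sigma^2}+\frac{C_\tau}{n\sigma^4}.
\]
Choose $R$, then $\tau$, then $n$. By \eqref{eq:test}, $M_{1/2}(T)$ is as small as we
wish, with $T$ independent of $V$. Lemma~\ref{lem:cg} gives $p(V)\le-c$. \qed

\section{Exact asymptotics in dimension two}\label{sec:exact}

Call a sequence of nonnegative kernels $V_j$ on $\R^2$ \emph{concentrating} if
\[
 \lambda(V_j)=1\qquad\text{and}\qquad\sup_{|x|\ge r}V_j(x)\longrightarrow0
 \quad\text{for every }r>0 .
\]
We show that $p(V_j)$ has the same limit along all such sequences. We first reduce
the problem to a finite time, uniformly in the kernel, and then compare two sequences
at that time.

\subsection{A uniform finite-size estimate}

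\begin{proposition}\label{prop:size}
Suppose that $\lambda(V)=1$ and $0\le V(x)\le1$ for $|x|\ge1$. Fix $s\in(0,1)$ and put
$m_n=\E W_n(f)^s$. For integers $n\ge n_0(s)$,
\[
 \Big|p(V)-\frac{\log m_n}{sn}\Big|\le s+C_s\frac{\log n}n .
\]
\end{proposition}

\begin{proof}
Constants may depend on $s$. For a random variable $\xi\ge0$, H\"older's inequality gives
\begin{equation}\label{eq:pz}
 \E\xi^s\ge(\E\xi)^{2-s}(\E\xi^2)^{s-1}.
\end{equation}
So $ce^{-2n}\le m_n\le1$, by Lemma~\ref{lem:two}(iii).

\emph{Upper bound on $p$.} Let $\rho$ be a probability measure on $[0,\sqrt{n+1})^2$.
Averaging over the noise in $[0,1]$, we obtain
\[
 \E W_{n+1}(\rho)^s\le\E W_n(p_1*\rho)^s
 \le m_n\sum_\square\big(\sup_\square p_1*\rho\big)^s\le Cnm_n .
\]
Lemma~\ref{lem:cg} gives $p\le(\log m_n+C\log n)/(sn)$.

\emph{Energy at record times.} For a density $A\ge0$, write $|A|=\int A$ and
$\cE(A)=\ip A{\varphi*A}$. Put $u_k=Z_{0,k}(f,\cdot)$. Call $k$ a \emph{record} if
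$m_ie^{10i}\le m_ke^{10k}$ for all $i\le k$. We claim that
\begin{equation}\label{eq:energy}
 \E\,\cE(u_k)^{s/2}\le Cm_k\qquad\text{if $k$ is a record.}
\end{equation}
Outside the unit disc, $\mu\le\varphi+1$. Splitting $\varphi=g*\mu$ accordingly and using
Lemma~\ref{lem:two}(i), we get $\varphi(x)\le C$ for $|x|\ge2$. For large $L$, the
function $\psi=(\varphi-L)_+$ thus satisfies $\psi\le L^{-1}\varphi^2\1_{|x|\le2}$. By
Lemma~\ref{lem:two}(ii),
\[
 e^{\cH}\psi\le C\varphi\int\varphi\psi\le\frac CL\varphi\le\frac CL\psi+C .
\]
So $Y_k=\ip{u_k}{\psi*u_k}$ obeys $\E[Y_{k+1}\mid\cF_k]\le(C/L)Y_k+C|u_k|^2$. Fix $L$ so
large that $(C/L)^{s/2}\le e^{-11}$. By concavity,
$\E Y_{k+1}^{s/2}\le e^{-11}\E Y_k^{s/2}+Cm_k$. Since $Y_0\le C$ and $m_0=1$, at a record
\[
 \E Y_k^{s/2}\le C\sum_{i\le k}e^{-11(k-i)}m_i\le Cm_k .
\]
As $\cE(u_k)\le Y_k+L|u_k|^2$, this proves \eqref{eq:energy}.

\emph{Doubling at record times.} Let $k\ge2$ be a record. We have
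$\sum_\square\E|u_k\1_\square|^s\ge m_k$. By Jensen's inequality and Gaussian tails, the
squares at distance more than $Ck$ from the origin contribute at most $m_k/2$. So there
is a square $\square$ for which $A=u_k\1_\square$ satisfies $\E|A|^s\ge ck^{-2}m_k$. By
time reversal, $A'=\1_\square Z_{k+1,2k+1}(\cdot,f)$ is an independent copy of $A$. Since
$f\le1$,
\[
 W_{2k+1}(f)\ge\xi:=Z_{k,k+1}(A,A').
\]
Given $A$ and $A'$, the mean of $\xi$ is at least $c|A||A'|$. By Lemma~\ref{lem:two}(ii),
its second moment is at most $C\cE(A)\cE(A')$. Applying \eqref{eq:pz} conditionally, and
then H\"older's inequality and \eqref{eq:energy}, we obtain
\begin{equation}\label{eq:double}
 m_{2k+1}^{1/2}\ge c\,\E\big[|A|^{2-s}\cE(A)^{s-1}\big]
 \ge c\,\frac{(\E|A|^s)^{(2-s)/s}}{(\E\,\cE(A)^{s/2})^{(2-2s)/s}}\ge k^{-C}m_k .
\end{equation}

\emph{Lower bound on $p$.} Put $\alpha_n=n^{-1}\log m_n$, so that $-10\le\alpha_n\le0$
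for large $n$. Let $k$ maximize $m_ie^{10i}$ over $0\le i\le n$. Then $k$ is a record. From
$e^{10k}\ge m_ne^{10n}\ge ce^{8n}$ we get $k\ge3n/4$ for large $n$. Moreover,
$k\alpha_k\ge n\alpha_n+10(n-k)\ge k\alpha_n$. By \eqref{eq:double}, the integer
$n'=2k+1\ge3n/2$ satisfies
\[
 \alpha_{n'}\ge\alpha_n-C\frac{\log n}n .
\]
Iterating and summing the errors gives
$\limsup_{i}\alpha_i\ge\alpha_n-Cn^{-1}\log n$. On the other hand, the third inequality
in \eqref{eq:chen}, with Lemmas~\ref{lem:start} and~\ref{lem:two}(iii), gives
$\limsup_i\alpha_i\le s(p+s)$.
\end{proof}

\subsection{Convergence for two replicas}

\begin{lemma}\label{lem:res}
There is a strongly continuous semigroup $\mathsf S_t$ on $L^2(\R^4)$ such that, along
every concentrating sequence, $e^{t\cH_2}\to\mathsf S_t$ in operator norm for all $t>0$.
\end{lemma}

\begin{proof}
Let $\sG_2=(2-\Delta)^{-1}$ and $R_j=(2-\Delta-V_j)^{-1}=\sG_2+\sG_2V_jR_j$. Then
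$R_j\ge\sG_2$ and $\|R_j\|=1$. For $u\ge0$ we have $0\le V_jR_ju\le(2-\Delta)R_ju$. Testing
against a bump function gives $\int_{|x|\le1}V_j|R_ju|\le C\|u\|_2$, and by positivity this
holds for all $u\in L^2$. Let $\Pi$ be the orthogonal projection onto $g$. Splitting $V_j$
at a radius $r\le1$, we find
\[
 \|(1-\Pi)(R_j-\sG_2)\|\le\sup_{|x|\ge r}V_j+C\sup_{|y|\le r}\|g(\cdot-y)-g\|_2 .
\]
The left side therefore tends to zero. By symmetry, $R_j=\sG_2+\kappa_j\Pi+o(1)$ in norm,
with $\kappa_j\in[0,1]$. The convex function $\kappa\mapsto\|\sG_2+\kappa\Pi\|$ equals $1/2$
at $0$, so it equals $1$ at only one point $\kappa_*\ge0$. Hence
$R_j\to R_*=\sG_2+\kappa_*\Pi$. This operator is injective, so $\cH_*=2-R_*^{-1}$ is
self-adjoint. Since $r\mapsto e^{t(2-1/r)}$ extends continuously to $[0,1]$, we get
$e^{t(\Delta+V_j)}\to e^{t\cH_*}$ in norm. Tensor with the heat semigroup of the center of
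mass.
\end{proof}

\subsection{Universality at a fixed time}

\begin{proposition}\label{prop:lind}
Let $(V_j)$ and $(V_j')$ be concentrating. For fixed $T$ and $s\in(0,1)$, the difference
between the values of $\E W_T(f)^s$ for $V_j$ and for $V_j'$ tends to zero.
\end{proposition}

\begin{proof}
Let $h$ be the indicator of a large square, $Z=Z_{0,T}(f,h)$ and $F(z)=(z+\eps)^s$. Then
$|\E W_T(f)^s-\E F(Z)|\le\eps^s+P_f(h(B_T)=0)^s$. So it suffices to compare the values of
$\E F(Z)$. The first three derivatives of $F$ are bounded. Constants may depend on $T,h,F$.

\emph{Inserting gaps.} Cut $[0,T]$ into $n$ blocks of length $\delta=T/n$. Remove the noise
during the first and last $\eta$ units of time in each block, and call the resulting
partition function $Z^\eta$. It is a conditional expectation of $Z$. Let $\sP_t$ denote the
heat semigroup of any number of particles. By Lemma~\ref{lem:res},
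\[
 \lim_j\E(Z-Z^\eta)^2=\big\langle f^{\otimes2},
 \big(\mathsf S_T-(\sP_\eta\mathsf S_{\delta-2\eta}\sP_\eta)^n\big)h^{\otimes2}\big\rangle,
\]
which vanishes as $\eta\downarrow0$. We take the limits in the order $j\to\infty$,
$\eta\downarrow0$, $\delta\downarrow0$, and may therefore work with $Z^\eta$.

\emph{Replacing one block.} We change $V_j'$ into $V_j$ block by block. For a given block,
let $A$ be the density at its beginning, evolved from $f$ with $V_j$. Let $A'$ be the function
at its end, evolved backwards from $h$ with $V_j'$. The two partition functions to be compared
are $Z_0+D$ and $Z_0+D'$, where $Z_0=\ip A{\sP_\delta A'}$ and $D,D'$ are centered given
$A,A'$. By Taylor's formula,
\[
 |\E F(Z_0+D)-\E F(Z_0+D')|\le C\,\E\big|\E[D^2-D'^2\mid A,A']\big|+C\E|D|^3+C\E|D'|^3 .
\]
The conditional expectation equals
\[
 \big\langle(\sP_\eta A)^{\otimes2},\big(e^{(\delta-2\eta)\cH_2}-e^{(\delta-2\eta)\cH_2'}\big)
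 (\sP_\eta A')^{\otimes2}\big\rangle .
\]
By Lemma~\ref{lem:res}, this is at most $o(1)C_\eta|A|^2|A'|^2$ in absolute value. Its
expectation tends to zero, since $A,A'$ are independent and $\E|A|^2,\E|A'|^2\le C$. We will
show that, uniformly in $\eta$ and in the block,
\begin{equation}\label{eq:mom}
 \limsup_j\E D^m\le C\delta^{10m/27}\qquad(m=2,4).
\end{equation}
The same proof applies to $D'$. By Cauchy--Schwarz, $\limsup_j\E|D|^3\le C\delta^{10/9}$. The
total error over the $T/\delta$ blocks is then $O(\delta^{1/9})$, which proves the proposition.

\emph{Proof of \eqref{eq:mom}.} Let $a=\E A^{\otimes m}$ and $a'=\E A'^{\otimes m}$. As
$V_j\ge0$, gaps only decrease moments, so $a\le e^{t\cH_m}f^{\otimes m}$ for some $t\le T$.
Proposition~\ref{prop:few} and \eqref{eq:davies} give
\begin{equation}\label{eq:a}
 \sup_\square\|a\|_{L^{16}(\square)}\le C,\qquad\|e^{|x|_\infty}a\|_2\le C,
\end{equation}
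and likewise for $a'$. For $m$ independent paths and a pair $e=\{i,l\}$, put
$L_e=\int_\eta^{\delta-\eta}V_j(B^i_t-B^l_t)\dd t$. By inclusion--exclusion,
\[
 \E D^m=\int a(x)\,P_x^{\otimes m}\big[\Xi\,a'(B^1_\delta,\dots,B_\delta^m)\big]\dd x,\qquad
 \Xi=\sum_G\prod_{e\in G}(e^{L_e}-1),
\]
where $G$ ranges over the graphs on $\{1,\dots,m\}$ without isolated vertices. The sum over all
graphs is $e^{\sum L_e}$, so $0\le\Xi\le e^{\sum L_e}$. Put $\ell=\delta^{4/9}$ and distinguish
three events.

First, suppose that some path stays at distance more than $\ell$ from all the others. Each $G$
has an edge at this path, so $\Xi\le m(e^{\delta\eps_j}-1)e^{\sum L_e}$ with
$\eps_j=\sup_{|x|\ge\ell}V_j\to0$. This event contributes $o(1)\|a\|_2\|a'\|_2$.

Second, suppose that some path has oscillation more than $\ell$. By dyadic chaining, there are
$r\ge0$ and a dyadic subinterval of length $2^{-r}\delta$ on which some coordinate has an
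increment larger than $c\ell2^{-r/4}$ in absolute value. By \eqref{eq:davies} and positivity, the
kernel $e^{t\cH_m}(x,y)$ restricted to $|x-y|_\infty\ge b$ has norm at most $Ce^{Ct-b^2/2t}$. This
event therefore contributes at most
\[
 C\|a\|_2\|a'\|_2\sum_{r\ge0}2^r\exp\{-c\,\delta^{-1/9}2^{r/2}\}\le C\delta^2 .
\]

Otherwise, the initial and final configurations both lie in the set $\cN$ where each particle is
within $3\ell$ of another one. This event contributes at most $C\|a\1_\cN\|_2\|a'\1_\cN\|_2$. The
volume of $\cN$ in a unit cube is $O(\ell^m)$. Use the first bound of \eqref{eq:a} on the cubes
within distance $10\log(1/\ell)$ of the origin, and the second elsewhere. This gives
\[
 \|a\1_\cN\|_2^2\le C\ell^{7m/8}\log^{8}(1/\ell)\le C\ell^{5m/6}=C\delta^{10m/27},
\]
and the same for $a'$. This proves \eqref{eq:mom}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:2d}(ii)}

For two concentrating sequences, Propositions~\ref{prop:size} and~\ref{prop:lind}, with
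$m_n\ge ce^{-2n}$, give
\[
 \limsup_j|p(V_j)-p(V_j')|\le2s+2C_s\frac{\log n}n .
\]
Let $n\to\infty$ and then $s\downarrow0$. Subsequences of concentrating sequences are
concentrating, so $p(V_j)$ converges to a number $-c_*$ that does not depend on the sequence. By
part (i), $c\le c_*\le1/2$.

Now let $Q$ be as in (ii). A logarithmic cutoff in \eqref{eq:lambda} shows that
$\lambda(\beta)>0$. Put $R=\lambda(\beta)^{-1/2}\ge1/\beta$ and
$V_\beta=\beta^2R^2Q(R\,\cdot)$. Then $\lambda(V_\beta)=1$ and
$p(V_\beta)=p(\beta)/\lambda(\beta)$. It remains to check that $V_\beta$ concentrates as
$\beta\downarrow0$.

If $|x|^2Q(x)=O(1)$, then $V_\beta\le C\beta^2|x|^{-2}$. In the other case $rM'(r)=o(M(r))$, so
$M(R|x|)\le M(R)\max(1,|x|)$ for large $R$. A fixed test function in $\lambda(V_\beta)=1$ gives
$\beta^2M(R)=\int_{|x|\le1}V_\beta\le C$. Hence, uniformly in $|x|\ge r$,
\[
 V_\beta(x)\le o(1)\,\beta^2M(R|x|)\,|x|^{-2}\longrightarrow0 .
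\]
This completes the proof. \qed

\appendix
\section{The pinning free energy in dimension two}\label{app}

Theorem~\ref{thm:2d}(iii) follows from part (ii) once $\lambda=\lambda(\beta)$ is known up to a
factor $1+o(1)$.

\subsection{Integrable kernels}

This is the classical weak-coupling computation \cite{Sim}. By the Birman--Schwinger principle,
$\beta^{-2}$ is the top eigenvalue of $Q^{1/2}(\lambda-\Delta)^{-1}Q^{1/2}$. The kernel of
$(\lambda-\Delta)^{-1}$ is $L+k_\lambda(x-y)$, where $L=(\log(4/\lambda)-2\gamma)/4\pi$. As
$\lambda\to0$, we have $k_\lambda(x)\to-\frac1{2\pi}\log|x|$ and
$|k_\lambda(x)|\le C(1+|\log|x||)$. So $Q^{1/2}k_\lambda Q^{1/2}$ converges in Hilbert--Schmidt
norm, while $L\to\infty$. First-order perturbation of the rank-one part gives
\[
 \beta^{-2}=L\|Q\|_1-\frac1{2\pi\|Q\|_1}\iint Q(x)Q(y)\log|x-y|\dd x\dd y+o(1).
\]
Solving for $\lambda$ yields \eqref{eq:int}.

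\subsection{Critical kernels}

Put $\nu=\beta\sqrt A$, $r_1=\beta^{-2/\eps}$ and $l=\log r_1$. For $|x|>r_1$ we have
$\beta^2Q=\nu^2(1+O(\beta^2))|x|^{-2}$, and $\beta^2M(r_1)=2\pi\nu^2(l+m+o(1))$. Let $\bar u(r)$ be
the mean of $u$ on the circle of radius $r$. We have
\[
 \int\frac{(u-\bar u(|x|))^2}{|x|^2}\le\int|\nabla u|^2,\qquad
 |\bar u(r)-\bar u(r_1)|^2\le\frac{\log(r_1/r)}{2\pi}\int|\nabla u|^2\quad(r\le r_1).
\]
As $Q\le C(1+|x|)^{-2}$, these give
$\int_{|x|\le r_1}Q\,(u-\bar u(r_1))^2\le Cl^2\int|\nabla u|^2$. Expand $u^2$ around
$\bar u(r_1)$ in the disc, and bound the cross term by Young's inequality with weight
$\beta^{1/2}$. The quadratic form in \eqref{eq:lambda} then lies between two forms of the type
\begin{equation}\label{eq:shell}
 \big(1+O(\beta^{3/2}l^2)\big)\Big[2\pi b\,\bar u(r_1)^2
 +\tilde\nu^2\int_{|x|>r_1}\frac{u^2}{|x|^2}-\int|\nabla u|^2\Big],
\end{equation}
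where $\tilde\nu=\nu(1+o(\beta))$ and $b=\tilde\nu^2(l+m+o(1))$.

Since $\tilde\nu<1$, the nonradial Fourier modes contribute negatively to the bracket. A radial
eigenfunction with eigenvalue $\tilde\lambda$ is a multiple of $I_0(\tilde\lambda^{1/2}r)$ for
$r<r_1$ and of $K_{i\tilde\nu}(\tilde\lambda^{1/2}r)$ for $r>r_1$. With
$z=\tilde\lambda^{1/2}r_1$, the matching condition is
\begin{equation}\label{eq:match}
 \frac{zI_0'(z)}{I_0(z)}-\frac{zK_{i\tilde\nu}'(z)}{K_{i\tilde\nu}(z)}=b .
\end{equation}
The power series of $K_{i\tilde\nu}$ shows that, uniformly in small $\tilde\nu$ and $z\le1$, it
is a positive multiple of $\sin\theta+O(z^2)$, where
\[
 \theta=\tilde\nu\log(2/z)+\arg\Gamma(1+i\tilde\nu)
 =\tilde\nu\big(\log(2/z)-\gamma\big)+O(\tilde\nu^3).
\]
For $\theta$ near $\pi/2$, the number $z$ is exponentially small in $1/\beta$, and the left side
of \eqref{eq:match} is $\tilde\nu\cot\theta+O(z^2)$. By the intermediate value theorem,
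\eqref{eq:match} has a solution with $\theta=\frac\pi2-\tilde\nu(l+m+o(1))$. The function
$K_{i\tilde\nu}$ is positive on $[z,\tilde\nu]$ by the expansion, and on $[\tilde\nu,\infty)$ by its
differential equation. So the corresponding eigenfunction is positive, and $\tilde\lambda$ is the
top of the spectrum. Comparing the two expressions for $\theta$, and using
$1/\tilde\nu=1/\nu+o(1)$, we find
\[
 \log\frac2{\tilde\lambda^{1/2}}-\gamma=\frac\pi{2\nu}-m+o(1).
\]
This holds for both forms in \eqref{eq:shell}. Hence $\lambda\sim4\exp\{2m-2\gamma-\pi/\nu\}$,
which yields \eqref{eq:crit}. \qed

\end{document}
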